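\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newenvironment{Proof}{\par\noindent\textbf{Proof.}}{$\qquad \blacksquare$\par\medskip}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\CP}{\mathfrak A}
\newcommand{\M}{\widetilde M}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Rigidity of $C^*$-algebras of hyperbolic maps]{Rigidity of $C^*$-algebras associated with reversible extensions of hyperbolic maps}
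\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider self-coverings of closed manifolds with at least three expanding and three contracting directions. We prove that the $C^*$-algebra of the reversible extension of such a map determines the fundamental group of the mapping torus. No distinguished subalgebra or gauge action is used, and stable isomorphism suffices.
\par
Within this class, the $C^*$-algebra is a complete invariant of flip conjugacy for Anosov diffeomorphisms of nilmanifolds, and for reversible extensions of toral endomorphisms without eigenvalue one. The algebra of the time-one geodesic map determines a closed hyperbolic manifold of dimension at least four up to isometry.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction.}

Let $\al$ be a continuous map of a compact space $M$. Following Kwa\'sniewski and Lebedev \cite{KL} and Kwa\'sniewski \cite{Kw}, realize $\A=C(M)$ on a Hilbert space together with a partial isometry $U$ such that
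\begin{equation}\label{relations}
UaU^*=a\circ\al,\qquad U^*Ua=aU^*U,\qquad a\in\A .
\end{equation}
The operators $U^{*n}aU^n$ generate a commutative algebra $\B$, whose spectrum carries a reversible extension of $(M,\al)$. For topologically free systems, $C^*(\A,U)$ is the crossed product of that extension. The basic classification question is what these algebras remember about $\al$. In \cite{Kw} it is studied for $\B$: the spectrum of $\B$ is described for logistic maps, and the rotation number of a circle homeomorphism is recovered from it. The related question for inverse limits of tent maps was settled in \cite{BBS}. Here we take up the question for $C^*(\A,U)$, regarded as an abstract $C^*$-algebra.

For homeomorphisms this is the isomorphism problem for crossed products $C(M)\rtimes\Z$. Two homeomorphisms are \emph{flip conjugate} if one is conjugate to the other or to its inverse, and then their crossed products are isomorphic. The converse holds for irrational rotations \cite{PV}, \cite{Ri}. It also holds for transitive systems if the isomorphism is required to preserve $C(M)$, see \cite{BT}, and conjugacy can be read off from non-selfadjoint versions of the crossed product \cite{DK}. Without additional structure it fails badly for minimal systems. On the Cantor set the algebra sees only strong orbit equivalence \cite{GPS}, and on manifolds it need not see the dimension or the homotopy type \cite{Ph}. For an Anosov map, the finite-dimensional representations give the numbers of periodic orbits, but these numbers do not determine the map.

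We show that hyperbolicity in sufficiently many directions forces rigidity. Suppose that $\al$ is a self-covering of a closed manifold with at least three expanding and three contracting directions (Definition \ref{directions}). This includes every partially hyperbolic diffeomorphism whose strong stable and unstable bundles have rank at least three. The main result, Theorem \ref{main}, says that within this class \emph{the stable isomorphism class of the crossed product determines the fundamental group of the mapping torus of $\al$}. It leads to the following classifications.
\begin{itemize}
\item[-] An Anosov diffeomorphism of a nilmanifold with stable and unstable bundles of rank at least three is determined by its $C^*$-algebra, up to flip conjugacy, among all Anosov diffeomorphisms of nilmanifolds (Theorem \ref{anosov}).
\item[-] For toral endomorphisms in the above class without eigenvalue $1$, the algebras are isomorphic exactly when the reversible extensions are flip conjugate (Theorem \ref{tori}). In particular, the corresponding polycyclic groups $\Z^n\rtimes_A\Z$ are distinguished from one another by their group $C^*$-algebras. For results of this kind on nilpotent groups see \cite{ER}.
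\item[-] A closed hyperbolic manifold of dimension at least four is determined up to isometry by the crossed product of its time-one geodesic map (Theorem \ref{geodesic}).
\end{itemize}

The information is carried by the non-recurrent orbits, which in these examples form a null set. Their representations contain the compact operators, and continuous families of such representations can be recognized in any $C^*$-algebra. On the other hand, a family of orbits with fewer parameters than there are expanding or contracting directions can be deformed into a family of non-recurrent ones. With three directions this applies to loops and to homotopies between them.

Both steps have predecessors. The link between wandering orbits and rank one operators goes back to Green \cite{Gr} and an Huef \cite{aH}. Pushing all iterates of a disc away from an open set is an idea of Hancock \cite{Ha} and Przytycki \cite{Pr}. We need a relative version in which the set to be avoided moves with the point. To our knowledge these ideas have not been combined before, and the classifications above are new.

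Section \ref{prelim} fixes the setting and describes the representations we use. Section \ref{general} contains the proof of the main result. Toral endomorphisms are treated in Section \ref{toral}, and geodesic flows and Anosov diffeomorphisms in Section \ref{reversible}.

\section{Preliminaries. Reversible extensions, hyperbolic directions and representations}\label{prelim}

Throughout, $M$ is a closed connected Riemannian manifold with distance $d$, and $\al:M\to M$ is a covering map, possibly a homeomorphism. A \emph{compactum} is a compact metrizable space, $\dim$ is the covering dimension, and $[K,Z]$ is the set of homotopy classes of maps $K\to Z$. We write $\K$ for the compact operators. Two $C^*$-algebras are \emph{stably isomorphic} if their tensor products with $\K$ are isomorphic.

\subsection{Reversible extensions and their algebras}
We identify the inverse limit of $(M,\al)$ with the space of two-sided orbits
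$$
X=\{x=(x_n)_{n\in\Z}\in M^\Z:\ \al(x_n)=x_{n+1}\},\qquad (\sigma x)_n=x_{n+1}.
$$
The sets $\{y:d(y_{-J},x_{-J})<\delta\}$, where $J\ge0$ and $\delta>0$, form a base of neighbourhoods of $x$. The projection $p(x)=x_0$ is a locally trivial bundle over $M$ whose fibre $F$ is a totally disconnected compactum. If $\al$ is invertible, then $(X,\sigma)=(M,\al)$. Our main object is the crossed product
$$
\CP_\al=C(X)\rtimes_\sigma\Z ,
$$
generated by $C(X)$ and a unitary $U$ with $UgU^*=g\circ\sigma$. It corresponds to the case of a unitary $U$ in \eqref{relations}. The other cases are dealt with in Proposition \ref{parameters}.

We use two mapping tori:
\begin{align*}
T&=(X\times\R)/\sim, & [x,t+1]&=[\sigma x,t],\\
T_\al&=(M\times[0,1])/\sim, & [y,1]&=[\al(y),0].
\end{align*}
Put $G_\al=\pi_1(T_\al)$. When a second system $(M',\beta)$ is present, its spaces are denoted by $X'$ and $T'$.

\subsection{Expanding and contracting directions}

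\begin{defn}\label{directions}
We say that $\al$ \emph{has $m$ expanding directions} if there are a continuous subbundle $E\subset p^*TM$ of rank at least $m$, constants $r>0$, $C\ge1$, $0<\lambda<1$, and a continuous map $e:\{v\in E:|v|\le r\}\to X$, such that for $v\in E_x$
\begin{align}
d\big(e(v)_0,\exp_{x_0}v\big)&=o(|v|)\quad\text{uniformly in }x,\label{H1}\\
d\big(e(v)_{-j},x_{-j}\big)&\le C\lambda^j|v|,\qquad j\ge0,\label{H2}
\end{align}
and $e(0_x)=x$. \emph{Contracting directions} are defined in the same way, with $j$ in place of the index $-j$ in \eqref{H2}. If $\al$ has $m$ directions of each kind, we call it \emph{$m$-hyperbolic}.
\end{defn}

Nothing is assumed about the remaining directions.

\begin{ex}\label{ex-tori}
A nonsingular matrix $A\in M_n(\Z)$ defines a covering of $\T^n=\R^n/\Z^n$. Let $E$ be the real invariant subspace corresponding to the eigenvalues of modulus greater than $1$, or to those of modulus less than $1$. Put $e(v)=(x_j+A^jv)_{j\in\Z}$. This shows that $A$ is $m$-hyperbolic if it has at least $m$ eigenvalues on each side of the unit circle, counted with multiplicity.
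\end{ex}

\begin{ex}\label{ex-ph}
Let $\al$ be a partially hyperbolic diffeomorphism with splitting $E^s\oplus E^c\oplus E^u$. By the strong stable manifold theorem \cite{HPS}, the local strong unstable manifolds form a continuous family of $C^1$-discs, tangent to $E^u$ and uniformly exponentially contracted by $\al^{-1}$. Writing them as graphs over $E^u$ in exponential charts gives a map $e$ as above. The same applies to $E^s$. Thus $\al$ is $m$-hyperbolic for $m=\min(\rank E^s,\rank E^u)$. This covers Anosov diffeomorphisms and time-one maps of Anosov flows.
\end{ex}

\subsection{Representations associated with orbits}
For $x\in X$ let $\pi_x$ be the representation of $\CP_\al$ on $\ell^2(\Z)$ given by
$$
\pi_x(g)\xi_n=g(\sigma^nx)\xi_n,\qquad \pi_x(U)\xi_n=\xi_{n-1},
$$
where $(\xi_n)$ is the standard basis. For aperiodic $x$ it is irreducible, and its equivalence class determines and is determined by the orbit of $x$. We call $x$ \emph{non-recurrent} if some neighbourhood of $x$ contains no $\sigma^nx$ with $n\neq0$, and \emph{recurrent} otherwise.

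Recall that a system is \emph{topologically free} if for each $n\ge1$ the points of period $n$ have empty interior. In that case every nonzero ideal of the crossed product has nonzero intersection with the algebra of functions. See \cite{AS} for homeomorphisms and \cite[Thm. 2.6]{ELQ} for partial homeomorphisms.

\begin{lem}\label{irreps}
An infinite-dimensional irreducible representation $\pi$ of $\CP_\al$ whose image contains a nonzero compact operator is equivalent to $\pi_x$ for an aperiodic $x$.
\end{lem}
\begin{Proof}
The representation factors through $C(Z)\rtimes\Z$, for a closed invariant $Z\subset X$, in such a way that it is faithful on $C(Z)$. By irreducibility, every nonempty open invariant subset of $Z$ is dense. If the fixed points of some $\sigma^n|_Z$, $n\geq1$, had nonempty interior, then $\sigma^n$ would be the identity on $Z$ and $\pi$ would be finite-dimensional. Hence $Z$ is topologically free.

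The ideal $\pi^{-1}(\K)$ therefore contains a nonzero $g\in C(Z)_+$. A finite-dimensional eigenspace of $\pi(g)$ contains a joint unit eigenvector $\xi$ of $C(Z)$, corresponding to some $x\in Z$. The vectors $\pi(U)^{-n}\xi$ are joint eigenvectors corresponding to the points $\sigma^nx$, and they span a dense subspace. So the orbit of $x$ is dense in $Z$, and $x$ is aperiodic. These vectors thus form an orthonormal basis in which $\pi=\pi_x$.
\end{Proof}

\begin{lem}\label{rank}
Let $a\in\CP_\al$ be positive, and let $x$ be an aperiodic point with $\pi_x(a)\ne0$. Then $x$ has an open neighbourhood $V$ such that
$$
\#\{n\in\Z:\sigma^ny\in V\}\le\rank\pi_y(a),\qquad y\in X.
$$
\end{lem}
\begin{Proof}
Some diagonal entry of $\pi_x(a)$ is positive. After conjugating $a$ by a power of $U$ and rescaling, we may assume $\langle\pi_x(a)\xi_0,\xi_0\rangle=1$. Choose $b=\sum_{|j|\le l}b_jU^j$, with $b_j\in C(X)$, such that $\|a-b\|<1/4$. Then $|b_0(x)-1|<1/4$. Take $V\ni x$ so small that $|b_0-1|<1/2$ on $V$ and $V\cap\sigma^jV=\emptyset$ for $0<|j|\le l$.

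Let $P$ be the projection onto the closed span of those $\xi_n$ for which $\sigma^ny\in V$. The operator $P\pi_y(b)P$ is diagonal, and $\|P\pi_y(a)P-P\|\le3/4$. Hence $P\pi_y(a)P$ is invertible on the range of $P$.
\end{Proof}

By \cite[Section 2]{Kw}, a general pair $(\A,U)$ satisfying \eqref{relations} determines a closed set of parameters $Y\subset M$. The spectrum of $\B$ is then $\M=\bigcup_{N\in\N}M_N\cup X$. The sets $M_N$ are clopen copies of $Y$, and the dynamics carries $M_N$ homeomorphically onto $M_{N+1}$. The next statement shows that the choice of $Y$ does not affect our problem.

\begin{prop}\label{parameters}
Suppose that $\al$ has an expanding direction and that recurrent points are dense in $X$. For every pair $(\A,U)$ satisfying \eqref{relations}, the quotient of $C^*(\A,U)$ by its largest postliminal ideal is isomorphic to $\CP_\al$. Consequently, for two such maps $\al$ and $\beta$, an isomorphism (stable isomorphism) of the algebras $C^*(\A,U)$ induces an isomorphism (stable isomorphism) of $\CP_\al$ and $\CP_\beta$.
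\end{prop}
\begin{Proof}
Let $x$ be periodic and let $v\in E_x$ be small and nonzero. By \eqref{H1} and \eqref{H2}, the point $e(v)$ differs from $x$ and is backward asymptotic to it, so it is aperiodic. Thus aperiodic points are dense in $X$, and also in $\M$. By topological freeness, $C^*(\A,U)$ is the crossed product of $C(\M)$. The open set $\bigcup M_N$ gives an ideal isomorphic to $C(Y)\otimes\K$, with quotient $\CP_\al$.

It remains to see that $\CP_\al$ has no nonzero postliminal ideal. Such an ideal would contain a positive $a\ne0$ of rank at most one in every irreducible representation \cite[6.1]{Pe}. Since aperiodic points are dense, $\pi_x(a)\ne0$ for an aperiodic $x$. Lemma \ref{rank} gives a nonempty open $V$ met at most once by each aperiodic orbit. For $n\neq0$ the open set $V\cap\sigma^nV$ contains no aperiodic point, so it is empty. Then $V$ contains no recurrent point, a contradiction.
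\end{Proof}

In all examples of Sections \ref{toral} and \ref{reversible} there is an invariant probability measure of full support, so the proposition applies.

\section{The mapping torus and the spectrum of the crossed product}\label{general}

\subsection{Fell families and wandering maps}
We start with a notion that makes sense for every $C^*$-algebra $\CP$. The spectrum $\widehat\CP$ carries its usual topology, with open sets $\{\pi:\pi(I)\ne0\}$ for ideals $I$.

\begin{defn}
Let $K$ be a compactum. A continuous map $\varphi:K\to\widehat\CP$ is a \emph{Fell family} if for every $k_0\in K$
\begin{itemize}
\item[i)] the image of the representation $\varphi(k_0)$ contains a non-compact operator;
\item[ii)] there is $a\in\CP_+$ such that $\varphi(k_0)(a)\ne0$ and $\rank\varphi(k)(a)\le1$ for all $k$ near $k_0$.
\end{itemize}
\end{defn}

\begin{lem}\label{stable}
A stable isomorphism induces a homeomorphism of spectra under which Fell families correspond to Fell families.
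\end{lem}
\begin{Proof}
It suffices to consider the homeomorphism $\pi\mapsto\pi\otimes\mathrm{id}$ between the spectra of $\CP$ and $\CP\otimes\K$. It clearly respects i). If $a\in\CP$ satisfies ii), then so does its tensor product with a rank one projection. If $a\in\CP\otimes\K$ satisfies ii), then one of its diagonal entries is nonzero at $k_0$, and this entry satisfies ii).
\end{Proof}

Here is the dynamical counterpart.

\begin{defn}
A continuous map $x:K\to X$ is \emph{wandering} if for every $k_0\in K$ there is a neighbourhood $V$ of $x(k_0)$ such that $\sigma^nx(k)\notin V$ for all $n\ne0$ and all $k$ in a fixed neighbourhood of $k_0$. A continuous map $f:K\to T$ is \emph{wandering} if locally $f(k)=[x(k),t(k)]$ with $t$ continuous and $x$ wandering. We then put
$$
\widehat f(k)=[\pi_{x(k)}]\in\widehat{\CP}_\al .
$$
\end{defn}

The choice of the local lift is irrelevant. If $f$ is wandering, then so is $f\circ g$ for every continuous $g$. A continuous map whose restrictions to two closed sets are wandering is wandering on their union.

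\begin{thm}\label{dictionary}
The Fell families of $\CP_\al$ are exactly the maps $\widehat f$ with $f:K\to T$ wandering. Two wandering maps with the same Fell family are homotopic.
\end{thm}
\begin{Proof}
Let $f$ be wandering. The matrix entries of $\pi_x(a)$ depend continuously on $x$, so $\widehat f$ is continuous. Condition i) holds because $\CP_\al$ is unital and $\pi_x$ is infinite-dimensional. Condition ii) holds for any $a\in C(X)_+$ supported in $V$ with $a(x(k_0))=1$.

Conversely, let $\varphi$ be a Fell family. By Lemma \ref{irreps}, each $\varphi(k)$ corresponds to an aperiodic orbit $O(k)$. Fix $k_0$ and a point of $O(k_0)$. By ii) and Lemma \ref{rank}, this point has an open neighbourhood $V$ that meets $O(k)$ in at most one point for all $k$ near $k_0$. For every open $W\subset X$ the set
$$
\{k:O(k)\cap W\ne\emptyset\}=\{k:\varphi(k)(C_0(W))\ne0\}
$$
is open. Taking $W=V$, we see that $O(k)\cap V$ is a single point $x(k)$ for $k$ near $k_0$. Taking $W\subset V$, we see that $x(k)$ is continuous. Uniqueness of $x(k)$ shows that this local lift is wandering.

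Let $x$ and $\tilde x$ be two wandering local lifts of $\varphi$. Then $\tilde x(k)=\sigma^{n(k)}x(k)$ for a unique integer $n(k)$, and this integer is locally constant. Indeed, for $k$ near $k_1$ the point $\sigma^{-n(k_1)}\tilde x(k)$ lies on $O(k)$ and is close to $x(k_1)$, so it equals $x(k)$.

Choose finitely many lifts $x^i$ whose open domains cover $K$, and write $x^j=\sigma^{n_{ji}}x^i$ on the overlaps. Let $(\rho_l)$ be a subordinate partition of unity and put $t_i=\sum_l\rho_ln_{li}$. Then $t_i=t_j+n_{ji}$. Hence the formulas $f=[x^i,t_i]$ define a wandering map with $\widehat f=\varphi$.

Finally, suppose $\widehat f=\widehat g$. By local constancy of $n(k)$ we can write locally $f=[x,t]$ and $g=[x,t+\tau]$ with $\tau$ continuous. Since the orbits are aperiodic, $\tau$ is a globally defined function on $K$. The maps $[x,t+s\tau]$, $0\le s\le1$, form a homotopy.
\end{Proof}

Fix a stable isomorphism between $\CP_\al$ and $\CP_\beta$. By Lemma \ref{stable} and Theorem \ref{dictionary}, for every wandering $f:K\to T$ there is a wandering $f':K\to T'$ such that $\widehat{f'}$ corresponds to $\widehat f$. We call $f'$ a \emph{transfer} of $f$. It is unique up to homotopy. Moreover, $f'\circ g$ is a transfer of $f\circ g$, and $f$ is a transfer of $f'$ for the inverse isomorphism. So far hyperbolicity has played no role.

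\subsection{Construction of wandering maps}
We now show that wandering maps are abundant. The following lemma moves a family of points away from a moving target. It applies equally to contracting directions.

\begin{lem}\label{push}
Suppose that $\al$ has $m$ expanding directions. There is $\ep_0>0$ with the following property. Let $\dim K<m$, let $z:K\to X$ and $c:K\to M$ be continuous, and let $0<\ep\le\ep_0$. Then there is a continuous section $w(k)\in E_{z(k)}$ such that $|w|\le\ep$, $w=0$ wherever $d(z_0,c)\ge2\ep$, and
$$
d(e(w)_0,c)\ge\ep/2,\qquad d(e(w)_0,z_0)\le 1.1\,\ep\qquad\text{on }K.
$$
\end{lem}
\begin{Proof}
Choose $\ep_0\le r$ so that, on balls of radius $3\ep_0$, the exponential maps are injective and multiply distances by a factor of at least $0.9$. We also require that the left-hand side of \eqref{H1} is at most $|v|/10$ for $|v|\le\ep_0$.

On the compact set $K_1=\{d(z_0,c)\le2\ep\}$ put $\zeta=\exp_{z_0}^{-1}(c)$. Let $v$ be the orthogonal projection of $\zeta$ onto $E_z$. A map from a compactum of dimension less than $m$ into $\R^m$ can be uniformly approximated by maps missing $0$, see \cite[Thm. VI 1]{HW}. Applying this successively in finitely many trivializations, we find a nowhere vanishing section $v'$ over $K_1$ with $|v'-v|\le\ep/10$.

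Set $\eta=-v'/|v'|$. Then $\langle\eta,\zeta\rangle=\langle\eta,v\rangle\le\ep/10$. Define
$$
w=\theta\eta,\qquad \theta=\min(\ep,\,2\ep-|\zeta|),
$$
on $K_1$, and $w=0$ elsewhere. This section is continuous. At every point of $K_1$ either $\theta=\ep$ or $|\zeta|\ge\ep$. Hence
$$
|w-\zeta|^2\ge\theta^2+|\zeta|^2-\ep^2/5\ge4\ep^2/5 .
$$
Both inequalities now follow from the choice of $\ep_0$.
\end{Proof}

Given $x:K\to X$, apply the lemma to $z=\sigma^n\circ x$ and replace $x$ by $\sigma^{-n}\circ e(w)$. We call this \emph{pushing $x$ away from $c$ at time $n$}. The new map is joined to the old one by the homotopy $\sigma^{-n}e(sw)$, $0\le s\le1$. During this homotopy the coordinate $x_j$, $j\le n$, moves by at most $C\lambda^{n-j}\ep$. For a push along contracting directions the coordinate $x_j$, $j\ge n$, moves by at most $C\lambda^{j-n}\ep$. We use the same constants for both kinds of directions.

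\begin{prop}\label{local}
Let $\al$ be $m$-hyperbolic, let $\dim K<m$, and let $L\subset K$ be closed. A continuous map $x:K\to X$ that is wandering on $L$ is homotopic, relative to $L$, to a wandering map.
\end{prop}
\begin{Proof}
By the form of the neighbourhoods in $X$, each point of $L$ has a neighbourhood in $L$ on which $d(x_{n-J},x_{-J})\ge\delta$ for all $n\neq0$, with some $J$ and $\delta>0$. By uniform continuity of $\al$, we may increase $J$ at the cost of decreasing $\delta$. So one pair $J,\delta$ works on all of $L$. We may replace $x$ by $\sigma^{-J}\circ x$ and apply $\sigma^J$ at the end. Thus we assume
\begin{equation}\label{sepL}
d(x_n(k),x_0(k))\ge\delta,\qquad k\in L,\ n\ne0 .
\end{equation}
It suffices to obtain such an inequality on all of $K$, with a smaller constant. All pushes below use $\ep\le\min(\ep_0,\delta/2)$ and have the current zeroth coordinate, fixed at the start of each step, as their target. By \eqref{sepL} they change nothing on $L$. Fix $N\ge3$ such that
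\begin{equation}\label{tail}
\sum_{j>N}C\lambda^j\le1/10 .
\end{equation}

\emph{Step 1: short periods.} Push $x$ away from $x_0$ at time $N!$ along expanding directions. The coordinate with index $N!$ is now at distance at least $\ep/2$ from the old zeroth coordinate, and the zeroth coordinate has moved by at most $\ep/10$. Denoting the new map again by $x$, we have $\al^{N!}(x_0)\ne x_0$ on $K$. Hence
\begin{equation}\label{short}
\al^j(x_0(k))\ne x_0(k),\qquad k\in K,\ 1\le j\le N .
\end{equation}

\emph{Step 2: positive times.} Put $c=x_0$. By \eqref{short} and compactness we can choose a new $\ep$ so small that the following holds.
\begin{itemize}
\item[$(*)$] For every $k\in K$ and $y\in X$, any two distinct times $n$ with $d(y_n,c(k))\le4\ep$ differ by more than $N$.
\end{itemize}
Let $x^{(0)}=x$. For $n=1,2,\dots$ obtain $x^{(n)}$ by pushing $x^{(n-1)}$ away from $c$ at time $n$, always with this $\ep$. For each fixed coordinate, the displacements produced by all sufficiently late pushes are bounded by the terms of a geometric series. Hence the concatenated homotopies converge uniformly in $X\subset M^\Z$. They give a homotopy, relative to $L$, from $x$ to a continuous map $y$.

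Fix $k$, and call $n\geq1$ \emph{active} if $d(x^{(n-1)}_n(k),c(k))<2\ep$. At an inactive time the push does not move the point $x^{(n-1)}(k)$. We estimate $d(y_n,c)$ at $k$ in three cases.

If $n$ is active, then $\ep/2\le d(x^{(n)}_n,c)\le3.1\,\ep$. By $(*)$ the next $N$ times are inactive. By \eqref{tail} all later pushes together move the $n$-th coordinate by at most $\ep/10$. Therefore
$$
0.4\,\ep\le d(y_n,c)\le4\ep .
$$
If $n$ and the next $N$ times are inactive, the same estimate of the later pushes gives $d(y_n,c)\ge1.9\,\ep$. Finally, suppose that $n$ is inactive and $n+j$ is active for some $1\le j\le N$. The first case gives $d(y_{n+j},c)\le4\ep$, and then $(*)$ gives $d(y_n,c)>4\ep$.

Since $x_0=c$, property $(*)$ also shows that the times $1,\dots,N$ are inactive. So $d(y_0,c)\le\ep/10$. Altogether,
\begin{equation}\label{forward}
d(y_n,y_0)\ge0.3\,\ep\qquad\text{on }K,\quad n\ge1 .
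\end{equation}

\emph{Step 3: negative times.} By \eqref{forward}, the map $y$ satisfies \eqref{short}. Hence $(*)$ holds for $c=y_0$ and some $\ep'\le\ep$. This property is symmetric under reversal of time. We may therefore repeat Step 2 at the times $-1,-2,\dots$, pushing along contracting directions. The resulting map $z$ satisfies $d(z_{-n},z_0)\ge0.3\,\ep'$ for $n\ge1$.

The times $-1,\dots,-N$ are inactive, so $d(z_j,y_j)\le\ep'/10$ for all $j\ge0$. Together with \eqref{forward} this gives $d(z_n,z_0)\ge\ep/10$ for $n\ge1$. Thus $z$ is wandering.
\end{Proof}

\begin{thm}\label{position}
Let $\al$ be $m$-hyperbolic, let $\dim K<m$, and let $L\subset K$ be closed. A continuous map $f:K\to T$ that is wandering on $L$ is homotopic, relative to $L$, to a wandering map.
\end{thm}
\begin{Proof}
Let $q:K\to\R/\Z$ be the composition of $f$ with the projection $[x,t]\mapsto t$. Cover the circle by closed arcs $I_1,I_2$, each contained in the interior of a proper closed arc $I_i'$. On $q^{-1}(I_1')$ we can write $f=[x,t]$ with $x$ and $t$ continuous. Proposition \ref{local} gives a homotopy $x^s$ on this set, relative to its intersection with $L$, that ends in a wandering map.

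Choose a continuous $\chi:\R/\Z\to[0,1]$ equal to $1$ on $I_1$ and supported in the interior of $I_1'$. The formula $[x^{s\chi(q(k))}(k),t(k)]$, extended by $f$, defines a homotopy on $K$ relative to $L$. It does not change $q$, and its final map is wandering on $L\cup q^{-1}(I_1)$. Now repeat the argument with $I_2$, relative to this larger closed set.
\end{Proof}

\subsection{Invariance of the fundamental group}

\begin{thm}\label{classes}
Let $\al$ and $\beta$ be $m$-hyperbolic. A stable isomorphism between $\CP_\al$ and $\CP_\beta$ induces bijections
$$
\Theta:[K,T]\longrightarrow[K,T'],\qquad \dim K\le m-2,
$$
natural in the compactum $K$. They send the class of a wandering map to the class of its transfer.
\end{thm}
\begin{Proof}
By Theorem \ref{position}, every class contains a wandering map. Since $\dim(K\times[0,1])<m$, the same theorem shows that two homotopic wandering maps are joined by a homotopy that is wandering as a map on $K\times[0,1]$. A transfer of this homotopy joins transfers of the two maps. Hence $\Theta$ is well defined. Naturality follows from the properties of transfers, and the inverse isomorphism induces $\Theta^{-1}$.
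\end{Proof}

If $\al$ is not invertible, $T$ is not locally connected, and $G_\al$ is not its ordinary fundamental group. We recover $G_\al$ from maps into classifying spaces. For a countable group $G$, let $BG$ be a connected aspherical CW-complex with fundamental group $G$.

\begin{lem}\label{skeleton}
Naturally in $G$, the set $[T,BG]$ is the set of conjugacy classes of homomorphisms $G_\al\to G$. Moreover, there are compacta $S_1\subset S$, with $\dim S_1\le1$ and $\dim S\le2$, and a map $\iota:S\to T$ such that
\begin{itemize}
\item[i)] every map $S\to BG$ is homotopic to $c\circ\iota$ for some $c:T\to BG$;
\item[ii)] the homotopy class of $c$ is determined by that of $c\circ\iota|_{S_1}$;
\item[iii)] if $\dim L\le1$, every map $L\to T$ is homotopic to $\iota\circ g$ for some $g:L\to S$.
\end{itemize}
\end{lem}
\begin{Proof}
The space $T$ is the inverse limit of copies of $T_\al$ with bonding map $[y,t]\mapsto[\al(y),t]$. This is the time-one map of the suspension semiflow, so it is homotopic to the identity. The functor $[\,\cdot\,,BG]$ turns inverse limits of compacta into direct limits \cite[Ch. I, \S5]{MS}. Hence $[T,BG]=[T_\al,BG]$, which gives the first assertion.

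Triangulate $M$, with skeleta $M^i$, and choose a homotopy from $\al$ to a cellular map $\bar\al$. Lifting it through the bundle $p$, we get a map $\bar\sigma:X\to X$ homotopic to $\sigma$, with $p\bar\sigma=\bar\al p$. The mapping torus $\bar T$ of $\bar\sigma$ is homotopy equivalent to $T$. Let $\bar T^i$ be the image in $\bar T$ of
$$
\big(p^{-1}(M^i)\times\{0\}\big)\cup\big(p^{-1}(M^{i-1})\times[0,1]\big).
$$
Since $p$ is trivial over each simplex, $\bar T^i$ is obtained from $\bar T^{i-1}$ by attaching finitely many copies of $D^i\times F$ along $\partial D^i\times F$. In particular $\dim\bar T^i\le i$. Put $S=\bar T^2$ and $S_1=\bar T^1$, and let $\iota$ be the inclusion followed by the homotopy equivalence.

For $i\ge3$, every map $\partial D^i\times F\to BG$ extends over $D^i\times F$. Indeed, after a small homotopy it is locally constant in the variable from $F$, and $\pi_{i-1}(BG)=0$. Extending maps cell by cell gives i), and extending homotopies cell by cell gives ii).

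For iii), consider a map $L\to\bar T^i$ with $i\ge3$. As in Lemma \ref{push}, its $D^i$-coordinate can be perturbed inside each cell so as to miss the centre. The map can then be deformed radially into $\bar T^{i-1}$. Repeating this brings it into $S$.
\end{Proof}

\begin{thm}[Rigidity of the mapping torus group]\label{main}
Let $\al$ and $\beta$ be $3$-hyperbolic self-coverings of closed connected manifolds. If $\CP_\al$ and $\CP_\beta$ are stably isomorphic, then $G_\al\cong G_\beta$.
\end{thm}
\begin{Proof}
By Theorem \ref{position} we may assume that the map $\iota:S\to T$ of Lemma \ref{skeleton} is wandering. Let $\iota':S\to T'$ be its transfer. Given $c'\in[T',BG]$, use i) to choose $c\in[T,BG]$ with $c\circ\iota\simeq c'\circ\iota'$.

Let $\dim L\le1$ and $f\in[L,T]$. By iii) we have $f\simeq\iota\circ g$, and so $\Theta(f)\simeq\iota'\circ g$. Therefore
\begin{equation}\label{adjoint}
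c\circ f\simeq c'\circ\Theta(f)\qquad\text{for all such }L\text{ and }f .
\end{equation}
By ii), this property determines $c$. It follows that $c'\mapsto c$ is a well defined map $[T',BG]\to[T,BG]$, natural in $G$. It also follows that the analogous map built from $\Theta^{-1}$ is its inverse.

Thus we have bijections, natural in $G$, between $\Hom(G_\beta,G)$ and $\Hom(G_\al,G)$ modulo conjugation. The identities of $G_\beta$ and $G_\al$ correspond to homomorphisms $\theta:G_\al\to G_\beta$ and $\theta':G_\beta\to G_\al$. By naturality, $\theta\theta'$ and $\theta'\theta$ are inner automorphisms. Hence $\theta$ is an isomorphism.
\end{Proof}

\section{Reversible extensions of endomorphisms of tori}\label{toral}

Square integer matrices $A$ and $B$ are \emph{shift equivalent over $\Z$} if there are integer matrices $R,S$ and $l\ge0$ such that
$$
RA=BR,\qquad SB=AS,\qquad SR=A^l,\qquad RS=B^l .
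$$
For unimodular matrices this is conjugacy in $GL_n(\Z)$.

\begin{thm}\label{tori}
Let $A$ and $B$ be nonsingular square integer matrices. Suppose that neither has eigenvalue $1$, and that each has at least three eigenvalues inside and at least three outside the unit circle, counted with multiplicity. The following conditions are equivalent:
\begin{itemize}
\item[i)] $\CP_A$ and $\CP_B$ are stably isomorphic;
\item[ii)] $\CP_A$ and $\CP_B$ are isomorphic;
\item[iii)] the inverse limit systems of $A$ and $B$ are flip conjugate;
\item[iv)] $A$ is shift equivalent over $\Z$ to $B$, or $B$ is unimodular and $A$ is shift equivalent over $\Z$ to $B^{-1}$.
\end{itemize}
\end{thm}
\begin{Proof}
A shift equivalence gives the conjugacy $(x_j)\mapsto(Rx_j)$ of the inverse limits, with inverse $(y_j)\mapsto(Sy_{j-l})$. Hence iv) implies iii). The implications iii)$\Rightarrow$ii)$\Rightarrow$i) are clear.

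Assume i). By Example \ref{ex-tori} and Theorem \ref{main}, $G_A\cong G_B$. If $A$ has size $n$, then
$$
G_A=D_A\rtimes_A\Z,\qquad D_A=\bigcup_{j\ge0}A^{-j}\Z^n\subset\Q^n .
$$
Since $1$ is not an eigenvalue, $D_A/(A-1)D_A$ is a torsion group. So $D_A$ consists exactly of those elements of $G_A$ whose image in the abelianization has finite order. The same holds for $B$. The isomorphism therefore restricts to an isomorphism $R:D_A\to D_B$ with $RA=B^{\pm1}R$, and $R$ is an invertible rational matrix.

If the sign is negative, then $\det A\cdot\det B=1$. In this case both matrices are unimodular, and we replace $B$ by $B^{-1}$. So we may assume $RA=BR$. Replacing $R$ by $B^jR$ with $j$ large makes it integral. For large $l$ the matrix $S=A^lR^{-1}$ is integral too, and $R,S$ form a shift equivalence.
\end{Proof}

\begin{cor}
Let $A\in GL_n(\Z)$ and $B\in GL_{n'}(\Z)$ satisfy the assumptions of Theorem \ref{tori}. The group $C^*$-algebras of $\Z^n\rtimes_A\Z$ and $\Z^{n'}\rtimes_B\Z$ are stably isomorphic if and only if the groups are isomorphic.
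\end{cor}
\begin{Proof}
The Fourier transform identifies the first algebra with $\CP_{A^{t}}$ and the second with $\CP_{B^{t}}$, where $t$ denotes transposition. By Theorem \ref{tori}, stable isomorphism makes $A^t$ conjugate to $(B^t)^{\pm1}$ in $GL_n(\Z)$. Then $A$ is conjugate to $B^{\pm1}$, and the groups are isomorphic. The converse is clear.
\end{Proof}

\begin{ex}
Consider the automorphisms $A=P\oplus P\oplus P$ and $B=P\oplus P\oplus Q$ of $\T^6$, where
$$
P=\begin{pmatrix}3&10\\1&3\end{pmatrix},\qquad Q=\begin{pmatrix}3&5\\2&3\end{pmatrix}.
$$
The matrices $P$ and $Q$ describe multiplication by $3+\sqrt{10}$ on $\mathcal O=\Z[\sqrt{10}]$ and on its non-principal ideal $\mathfrak p=(2,\sqrt{10})$. So $A$ and $B$ have the same characteristic polynomial, the same entropy, and the same number of periodic orbits of each period. By Steinitz's theorem the modules $\mathcal O^3$ and $\mathcal O^2\oplus\mathfrak p$ are not isomorphic, so $A$ is not conjugate to $B$. It is not conjugate to $B^{-1}$ either, because the traces are $18$ and $-18$. Hence $\CP_A$ and $\CP_B$ are not stably isomorphic.
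\end{ex}

\section{Geodesic flows and Anosov diffeomorphisms}\label{reversible}

In this section the initial system is already reversible, so $\CP_\al=C(M)\rtimes_\al\Z$ and $G_\al=\pi_1(T)$.

\subsection{Time-one maps of geodesic flows}

\begin{thm}\label{geodesic}
Let $W$ and $W'$ be closed connected Riemannian manifolds of negative sectional curvature and dimension at least four. Let $\al$ and $\beta$ be the time-one maps of their geodesic flows on the unit tangent bundles. If $\CP_\al$ and $\CP_\beta$ are stably isomorphic, then $\pi_1(W)\cong\pi_1(W')$. If both manifolds have constant curvature $-1$, then the algebras are stably isomorphic if and only if $W$ and $W'$ are isometric.
\end{thm}
\begin{Proof}
The geodesic flow of $W$ is Anosov, with strong stable and unstable bundles of rank $\dim W-1\ge3$. So Theorem \ref{main} applies. The map $\al$ is homotopic to the identity, and the fibres of the unit tangent bundle are simply connected. Hence $G_\al\cong\pi_1(W)\times\Z$. By Preissmann's theorem $\pi_1(W)$ has trivial centre, so it is the quotient of $G_\al$ by its centre. This proves the first assertion.

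The second follows from Mostow's theorem \cite{Mo}: closed hyperbolic manifolds of dimension at least three with isomorphic fundamental groups are isometric.
\end{Proof}

\subsection{Classification of the algebras of Anosov diffeomorphisms}
A \emph{nilmanifold} is a quotient $N/\Gamma$ of a simply connected nilpotent Lie group by a lattice. Tori are the simplest examples. We use two classical results. By the theorem of Franks and Manning \cite{Fr}, \cite{Ma}, every Anosov diffeomorphism of a nilmanifold is topologically conjugate to a hyperbolic automorphism. By Mal'cev's theorem \cite[Thm. 2.11]{Ra}, a homomorphism from $\Gamma$ to a simply connected nilpotent Lie group extends uniquely to $N$.

In the next theorem the restriction on ranks is imposed on only one of the two maps.

\begin{thm}\label{anosov}
Let $\al$ and $\beta$ be Anosov diffeomorphisms of nilmanifolds. Suppose that the stable and unstable bundles of $\al$ have rank at least three. Then $\CP_\al\cong\CP_\beta$ if and only if $\al$ and $\beta$ are flip conjugate. If the bundles of $\beta$ also have rank at least three, then stable isomorphism of the algebras already implies flip conjugacy.
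\end{thm}
\begin{Proof}
Only the passage from algebras to maps needs proof. Topological conjugacy preserves the dimensions of stable and unstable manifolds. So we may assume that $\al$ and $\beta$ are hyperbolic automorphisms of $N/\Gamma$ and $N'/\Gamma'$. Then $G_\al=\Gamma\rtimes_\al\Z$ and $G_\beta=\Gamma'\rtimes_\beta\Z$.

\emph{Step 1: an isomorphism $G_\al\to G_\beta$ gives a flip conjugacy.} First let $\theta:G_\al\to G_\beta$ be any surjective homomorphism. Since $1$ is not an eigenvalue, $\Gamma$ and $\Gamma'$ are the kernels of the maps onto the torsion-free parts of the abelianizations. Both of these are $\Z$, and $\theta$ induces an isomorphism between them. Hence $\theta(\Gamma)=\Gamma'$ and $\ker\theta\subset\Gamma$. Mal'cev's theorem gives a surjection $\bar\theta:N\to N'$ such that
\begin{equation}\label{factor}
\bar\theta\circ\al=\Ad(\gamma)\circ\beta^{\pm1}\circ\bar\theta\qquad\text{for some }\gamma\in\Gamma'.
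\end{equation}
If $\theta$ is injective, then $\bar\theta$ is an isomorphism. It conjugates $\al$ to the map $y\Gamma'\mapsto\gamma\beta^{\pm1}(y)\Gamma'$. As $1$ is not an eigenvalue, induction along the central series gives $g\in N'$ with $\gamma\beta^{\pm1}(g)=g$. Left translation by $g$ conjugates $\beta^{\pm1}$ to that map.

Together with Theorem \ref{main}, this proves the last assertion. From now on assume that $\CP_\al\cong\CP_\beta$, with no restriction on $\beta$.

\emph{Step 2: $\beta$ is $2$-hyperbolic.} Otherwise, replacing $\beta$ by its inverse if necessary, its unstable bundle has rank one. The points with dense forward orbit form a dense union of stable leaves. Consider a path in a local product box whose unstable coordinate is not constant. It crosses an interval of local stable leaves, so it contains a point with dense forward orbit, and such a point is recurrent. Hence a wandering path stays locally in one stable leaf. In particular, the forward limit set of the orbit is constant along every wandering path in $T'$.

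Choose two distinct periodic orbits of $\beta$, and a heteroclinic orbit between them in each direction. These heteroclinic orbits are non-recurrent and have different forward limit sets. They correspond to two non-recurrent orbits of $\al$, which by Theorem \ref{position} can be joined by a wandering path in $T$. A transfer of this path gives a contradiction.

\emph{Step 3: there is a surjection $G_\al\to G_\beta$.} Choose a finite connected $2$-complex $S$ and a wandering map $\iota:S\to T$ that induces an isomorphism of fundamental groups. Let $\iota'$ be its transfer. We show that $\iota'_*$ is onto.

Let $\ell'$ be a loop in $T'$ based at a point of $\iota'(S)$. By Step 2 and Theorem \ref{position} we may assume that $\ell'$ is wandering. Let $h:S\vee S^1\to T$ be a transfer of $\iota'\vee\ell'$. The restriction $h|_S$ is homotopic to $\iota$, so it is onto on fundamental groups. Thus there is a loop $g$ in $S$ such that $h$ extends over a $2$-cell attached along the product of $g^{-1}$ and the circle $S^1$. By Theorem \ref{position} the extension can be made wandering. Its transfer restricts on $S\vee S^1$ to a map homotopic to $\iota'\vee\ell'$. Therefore $[\ell']=\iota'_*[g]$.

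\emph{Step 4: this surjection is injective.} The quotient of $\CP_\al$ by the common kernel of its $j$-dimensional irreducible representations is a direct sum of copies of $M_j(C(\T))$, one for each orbit of least period $j$. Hence $\al^j$ and $\beta^j$ have the same number of fixed points for every $j\geq1$. For a hyperbolic automorphism this number is $\prod_\mu|\mu^j-1|$, where $\mu$ runs over the eigenvalues of the derivative. So $\prod_{|\mu|>1}|\mu|$ has the same value for $\al$ and $\beta$. It has this value for $\beta^{-1}$ as well, since the determinants have modulus one.

Now use \eqref{factor}. Composition with $\Ad(\gamma)$ does not change eigenvalues. Hence the eigenvalues of $\al$ are those of $\beta^{\pm1}$ together with those of $\al$ on the Lie algebra of $\ker\bar\theta$. The latter have product of modulus one, and none of them lies on or outside the unit circle. So there are none, and $\bar\theta$ is an isomorphism. Step 1 completes the proof.
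\end{Proof}

\begin{rem}
The results above do not cover logistic maps, expanding maps, or pairs of Anosov diffeomorphisms each of which has a stable or unstable bundle of rank at most two. Step 2 shows that for rank one the method itself breaks down, since wandering paths no longer connect the non-recurrent orbits. We do not know whether the crossed product determines a hyperbolic automorphism of $\T^2$ up to flip conjugacy.
\end{rem}

\end{document}
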